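\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qq}{\overline{\mathbb{Q}}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{Effective determination of the perfect powers arising from products of terms in arithmetic progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Darmon and Granville proved, ineffectively, that the equation
$n(n+d)\cdots(n+(k-1)d)=by^\ell$ has finitely many coprime solutions for fixed $b$, $k\geq3$ and $\ell\geq2$ with $k+\ell>6$. For every prime exponent $\ell$, every $b$ and every $k\geq k_0(\ell)$ we give an algorithm that finds them all. For squares $k_0=5$, which is best possible. For odd $\ell$ we have $k_0\leq 8$ unless $\ell$ is a Wieferich prime to both bases $2$ and $3$, and $k_0\leq 16(\log\ell)^4$ in all cases. In particular, Faltings' theorem is effective for all twists of the corresponding Erd\H{o}s--Selfridge curves, whatever the rank of their jacobians. The results are unconditional.

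\medskip
Mathematics Subject Classification: 11D41, 11G30, 11F80
\end{abstract}

\section{Introduction}

Let $k\geq 3$ and $b\neq 0$ be integers and let $\ell$ be a prime. Consider the equation
\begin{equation}\label{eq:main}
n(n+d)\cdots(n+(k-1)d)=b\,y^{\ell},\qquad \gcd(n,d)=1,\quad y\neq 0, \tag{1.1}
\end{equation}
in integers $n,d,y$. A composite exponent can be replaced by any of its prime factors. Darmon and Granville obtained the following result (cf. [D-G 95]):

\begin{teo}\label{teo:DG}
If $k+\ell>6$, equation \eqref{eq:main} has finitely many solutions.
\end{teo}

Their proof appeals to Faltings' theorem and gives no bound for the solutions. Effective results are known when $d$ has few prime factors (see [Lev 08]), and the equation has been solved for small $k$ and restricted $b$ (see [BBGH 06]). For $b=1$ and large $k$, Bennett and Siksek bound $\ell$ in terms of $k$ ([B-S 20]) and then conclude by Theorem \ref{teo:DG}. For $b=1$ and fixed $\ell$, Pratt reduces the problem to finitely many lengths $k$ ([Pr 26]). None of these results bounds $n$ and $d$ for a general triple $(b,k,\ell)$.

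For odd $\ell$, let $u=u(\ell)$ be the least prime with $u^{\ell-1}\not\equiv1 \pmod{\ell^2}$. Equivalently, $u$ is the least prime that is not an $\ell$-th power in $\Q_\ell$. Put
$$
k_0(\ell)=\begin{cases}
5 & \mbox{if } \ell=2,\\
7 & \mbox{if } \ell\equiv 3 \ (\mathrm{mod}\ 4) \mbox{ or } u=2,\\
8 & \mbox{if } \ell\equiv 1 \ (\mathrm{mod}\ 4) \mbox{ and } u=3,\\
u^2-u+1 & \mbox{if } \ell\equiv 1 \ (\mathrm{mod}\ 4) \mbox{ and } u\geq5.
\end{cases}
$$

\begin{teo}\label{teo:main}
There is an algorithm which, given a prime $\ell$ and integers $k\geq k_0(\ell)$ and $b\neq0$, returns all the solutions of \eqref{eq:main}.
\end{teo}

\begin{teo}\label{teo:curves}
There is an algorithm which, given a prime $\ell$ and a polynomial $f\in\Q[x]$ having $k_0(\ell)$ simple rational roots in arithmetic progression, returns all the rational points of the curve $y^\ell=f(x)$.
\end{teo}

\noindent Remark: No prime falling in the last case of the definition of $k_0$ is known. Below $6.7\cdot10^{15}$ we have $k_0(\ell)\leq7$ except for $k_0(1093)=8$ (see section 5.3). Our method does not reach odd exponents with $k\leq6$. It gives a computable bound for the solutions, but no closed formula.

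\medskip
The use of modularity to bound heights of abelian varieties of $\GL_2$-type over $\Q$ is due to von K\"anel ([vK 21], see also [K-K 23] and [F-K 25]). Alp\"oge extended it to totally real fields of odd degree, and applied it to rational points through the hypergeometric family of the triangle group $(3,6,6)$ ([Al 21]). That is the case $\ell=3$ of the families used below. The search in section 3.5 follows the pattern of the conditional algorithms of [PVZ 16] and [A-L 24].

We show that an arithmetic progression gives rise to hypergeometric abelian varieties whose Galois representations are, up to twist, odd and of weight two over $\Q(\zeta_\ell)^+$. If $\ell\equiv1\pmod 4$ this field has even degree, and potential modularity produces an abelian variety only under a local hypothesis. We have several abelian varieties at our disposal for each progression, and we prove that at least one of them satisfies that hypothesis.

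\section{Main Tools}

\subsection{Galois representations and abelian varieties}

Throughout, $q$ denotes the coefficient prime and $\chi_q$ the cyclotomic character, which has Hodge--Tate weight $1$. The first result is [Sn 09, Corollary 1.1.2].

\begin{teo}\label{teo:Snowden}
Let $F$ be totally real and $q>5$. Let $r:G_F\to\GL_2(\Qq)$ be finitely ramified, odd, and de Rham with Hodge--Tate weights $\{0,1\}$ at every embedding, with $\chi_q^{-1}\det r$ of finite order. Assume that $\bar r|_{G_{F(\zeta_q)}}$ is irreducible. If $[F:\Q]$ is odd, or if $r|_{G_{F_v}}$ is indecomposable at some finite place $v\nmid q$, then $r$ occurs in the Tate module of an abelian variety over $F$.
\end{teo}

The second is a special case of [BGGT 14, Proposition 5.3.2].

\begin{teo}\label{teo:BGGT}
Let $\{r_\lambda\}$ be a weakly compatible system of representations of $G_K$, for a number field $K$, with distinct Hodge--Tate weights at each embedding. There is a set of primes $q$ of density one such that, if $\lambda\mid q$ and $r_\lambda$ is absolutely irreducible, then $\bar r_\lambda|_{G_{K(\zeta_q)}}$ is absolutely irreducible.
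\end{teo}

We will use Faltings' semisimplicity and isogeny theorems ([Fa 83]), together with two effective complements. Here $h_{\rm Fal}$ is the stable Faltings height.

\begin{teo}\label{teo:Faltings}
Let $K$ be a number field.

(a) Given $s\geq1$ and a finite set $S$ of primes containing $2$, one can compute a finite set $T$ of places of $K$, not above $S$, with the following property. Two representations $G_K\to\GL_s(\Z_2)$ unramified outside $S$ have the same character if they have the same Frobenius traces on $T$.

(b) If $D'$ is $K$-isogenous to an abelian variety $D/K$, then $h_{\rm Fal}(D')$ is bounded above by an explicit increasing function of $\dim D$, $[K:\Q]$ and $h_{\rm Fal}(D)$.
\end{teo}

Part (a) is in the proof of [Fa 83, Satz 5], see also [Al 21]. Part (b) follows from [G-R 14, Th\'eor\`eme 1.4].

We say that a semisimple $\Qq$-representation of $G_K$ is {\it of abelian origin} if each of its irreducible constituents occurs in $V_q(D)\otimes\Qq$ for some abelian variety $D/K$.

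\begin{lema}\label{lem:origin}
Let $\theta,\theta'$ be semisimple, finitely ramified $\Qq$-representations of $G_K$.

(a) If the restriction of $\theta$ to an open subgroup is of abelian origin, so is $\theta$.

(b) Suppose that the Frobenius traces of $\theta'$ are obtained from those of $\theta$ by applying a field automorphism $\iota$ of $\Qq$. If $\theta$ is of abelian origin, so is $\theta'$.

(c) If $\theta$ is of abelian origin and has rational Frobenius traces, then $\theta^{\oplus m}\cong V_q(D)\otimes\Qq$ for some $m\geq1$ and some abelian variety $D/K$.
\end{lema}

\pf Part (a) follows from Frobenius reciprocity and Weil restriction.

Let $D/K$ be simple, and let $Z$ be the centre of ${\rm End}_K(D)\otimes\Q$. By Faltings' theorems, $V_q(D)\otimes\Qq$ is a multiple of $\bigoplus_\tau U_\tau$, where $\tau$ runs over the embeddings $Z\to\Qq$ and the $U_\tau$ are irreducible and distinct. Non-isogenous simple varieties have no constituent in common. The trace of Frobenius at a good place $w$ on $U_\tau$ is $\tau(c_w)$, with $c_w\in Z$ independent of $\tau$ (cf. [Ri 76, Chapter II]).

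Now replace each constituent $U_\tau$ of $\theta$ by $U_{\iota\tau}$. By Chebotarev's theorem the result is $\theta'$, which gives (b). In (c) we may take $\theta'=\theta$ for every $\iota$. So for each $D$ the multiplicity of $U_\tau$ in $\theta$ is independent of $\tau$, and (c) follows. \qed

\subsection{Two hypergeometric families}

We work with one of the following two sets of data, where $\ell$ is an odd prime in case II:

\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
 & $N$ & $(a_0,a_1,a_2,a_\infty)$ & $(e_0,e_1,e_\infty)$ & $F$\\ \hline
I & $24$ & $(11,17,1,19)$ & $(2,4,6)$ & $\Q$\\
II & $2\ell$ & $(\ell,\,2\ell-4,\,2,\,\ell+2)$ & $(2\ell,\ell,2\ell)$ & $\Q(\zeta_\ell)^+$\\ \hline
\end{tabular}
\end{center}

In both cases $e_i$ is the order of $a_2+a_i$ in $\Z/N\Z$. Writing $\langle\cdot\rangle$ for the fractional part, we have
\begin{equation}\label{eq:hodge}
\sum_i\langle ja_i/N\rangle=2\qquad\mbox{for all } j\in(\Z/N\Z)^*. \tag{2.1}
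\end{equation}
In case I it suffices to check $j=1,5,7,11$. In case II put $s=j/\ell$. The four numbers $ja_i/N$ are $\frac12,\,-2s,\,s,\,s+\frac12$ modulo $1$, and $\langle s\rangle+\langle s+\frac12\rangle=\langle 2s\rangle+\frac12$. Quadruples satisfying \eqref{eq:hodge} index the Hodge classes of Fermat surfaces, and those of case II are among the standard ones of [A-S 83].

Let $V$ be the variety $A+B=C$, $ABC\neq0$, over $\Q$, and put $t=A/C$. Over $V$ consider the smooth projective curve with affine equation
$$y^N=x^{a_0}(x-1)^{a_1}(Cx-A)^{a_2}.$$
It is a tame cover of $\mathbb{P}^1$ branched at $0,1,t,\infty$, so the family extends smoothly over $\Z[1/N]$. The group scheme $\mu_N$ acts on it. Let $\cA\to V$ be the abelian subscheme of the jacobian on which $\mu_N$ acts through faithful characters. It has dimension $g=\varphi(N)$.

Put $M=\Q(\zeta_N)$. After base change to $M$, the ring $\Z[\zeta_N]$ acts on $\cA$. Each embedding $\sigma:M\to\Qq$ thus gives a $2$-dimensional summand $W_\sigma$ of $V_q(\cA)\otimes\Qq$, which is a representation of $\pi_1(V_M)$. We recall the classical properties of these representations (cf. [D-M 86] and [B-H 89]).

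\begin{itemize}
\item[(H1)] By the Chevalley--Weil formula, the eigenspaces of $\mu_N$ on the differentials of $\cA$ have dimensions $\sum_i\langle ja_i/N\rangle-1$. By \eqref{eq:hodge} these are all $1$. So at any $q$-adic point $W_\sigma$ has Hodge--Tate weights $\{0,1\}$ at every embedding.
\item[(H2)] The local monodromies along $A=0$, $B=0$ and $C=0$ have one eigenvalue equal to $1$. The other eigenvalue has order $e_0$, $e_1$ and $e_\infty$, respectively.
\item[(H3)] Scaling $(A,B,C)$ twists $W_\sigma$ by a character. So the projectivization of $W_\sigma$ comes from $U=\mathbb{P}^1_t\smallsetminus\{0,1,\infty\}$. Since no $a_i$ is divisible by $N$, it is geometrically irreducible.
\end{itemize}

\begin{lema}\label{lem:height}
There is a computable constant $c$ such that $h(t)\leq c\max(1,h_{\rm Fal}(\cA_z))$ for all $z\in V(\overline{\Q})$.
\end{lema}

\pf Geometrically $\cA_z$ depends only on $t$, so we may take $C=1$. By (H1) and (H3), the monodromy on each complex eigenspace is irreducible and preserves a hermitian form of signature $(1,1)$. It is therefore infinite, and the family is not isotrivial.

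On a finite cover $U'$ of $U$, equip $(\cA\times\cA^\vee)^4$ with a principal polarization and a theta structure. The theta constants define a non-constant map from $U'$ to a projective space, and this map can be computed. Hence $h(t)$ is effectively bounded by a linear function of the theta height. The explicit comparison of the theta height with $h_{\rm Fal}$ in [Paz 12] finishes the proof. \qed

\subsection{The generalized Fermat surface}

Fix non-zero integers $\alpha,\beta,\gamma$, and let $S$ be the set of primes dividing $N\alpha\beta\gamma$. Note that $2\in S$. Let $\cV$ be the complement of the zero section in the affine scheme
\begin{equation}\label{eq:fermat}
\alpha X^{e_0}+\beta Y^{e_1}=\gamma Z^{e_\infty} \tag{2.2}
\end{equation}
over $\Z$. Then $\cV(\Z)$ is the set of primitive solutions, and each $\cV(\Z_p)$ is compact. The scheme $\cV$ is smooth over $\Z[1/S]$, with geometrically connected fibres.

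The three terms of \eqref{eq:fermat} map the open set $XYZ\neq0$ to $V$, and we pull $\cA$ back to it. By (H2) the local monodromy along the boundary is now trivial. So $\cA$ extends to an abelian scheme over $\cV_\Q$ ([Gr 66, \S4]). By purity of the branch locus, $\cA[m]$ extends to a finite \'etale scheme over $\cV_{\Z[1/mS]}$. Thus $\cA_z$ has good reduction whenever $p\notin S$ and $z\in\cV(\Z_p)$.

Let $\Gamma_\nu$ be the image of $\pi_1(\cV_F)$ in $\Aut(\cA[\nu!])\times\Gal(M/F)$, and let $\Gamma=\varprojlim\Gamma_\nu$. A point $z\in\cV(K)$ over a field $K\supseteq F$ gives a homomorphism $\rho_z:G_K\to\Gamma$, well defined up to conjugation.

All the homomorphisms from $G_F$ to $\Gamma$ or $\Gamma_\nu$ considered below are continuous and lift the natural map to $\Gal(M/F)$. Let $p\leq\infty$, with the convention $\Z_\infty=\R$. Such a homomorphism is {\it admissible at $p$} if, for each place $w\mid p$ of $F$, its restriction to $G_{F_w}$ is conjugate to the homomorphism given by some $z\in\cV(\Z_p)$. It is {\it admissible} if this holds for all $p\leq\infty$.

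\section{Study of the admissible representations}

The aim of this section is the following result.

\begin{teo}\label{teo:fermat}
Assume that we are in case I, or in case II with $\ell\equiv3\pmod4$, or in case II with $\delta:=4\alpha\beta/\gamma^2$ not an $\ell$-th power in $\Q_\ell$. Then one can compute an upper bound for $h(\alpha X^{e_0}/\gamma Z^{e_\infty})$, valid for all primitive solutions of \eqref{eq:fermat} with $XYZ\neq0$.
\end{teo}

\subsection{Descent to the totally real field}

\begin{lema}\label{lem:descent}
The projectivization of $W_\sigma$ extends to a continuous homomorphism $R_\sigma:\Gamma\to\PGL_2(\Qq)$. For every real place of $F$ and every $z\in\cV(\R)$, the homomorphism $R_\sigma\circ\rho_z$ is non-trivial on complex conjugation.
\end{lema}

\pf Let $\Delta=\pi_1(V_{\overline\Q})$, and let $P_\sigma:\Delta\to\PGL_2(\Qq)$ be the projectivization of $W_\sigma$. Its image is irreducible, and it is topologically generated by three elements of orders $e_0,e_1,e_\infty$ with product $1$. If it had a non-trivial centralizer, it would lie in the normalizer of a torus, and two of the generators would have order $2$. So the centralizer is trivial.

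Let $x\in\pi_1(V_F)$. Conjugation by $x$ transforms $P_\sigma$ into $P_{\sigma'}$, where $\sigma'$ differs from $\sigma$ by an element of $\Gal(M/F)$. We claim that $P_{\sigma'}$ is conjugate to $P_\sigma$.

In case II we have $\sigma'\in\{\sigma,\bar\sigma\}$. On $\Delta$, the Weil pairing gives $W_{\bar\sigma}\cong W_\sigma^\vee\cong W_\sigma\otimes(\det W_\sigma)^{-1}$.

In case I, lift the first two generators to ${\rm SL}_2(\Qq)$. The lifts and their product have traces $0,\pm\sqrt2,\pm\sqrt3$, and changing the lifts produces every choice of signs. An irreducible pair of matrices is determined up to conjugacy by these three traces. This proves the claim.

There is therefore a unique $R_\sigma(x)\in\PGL_2(\Qq)$ such that
$$P_\sigma(xsx^{-1})=R_\sigma(x)P_\sigma(s)R_\sigma(x)^{-1}\qquad\mbox{for all } s\in\Delta.$$
By uniqueness, $R_\sigma$ is a homomorphism, and on the open subgroup $\pi_1(V_M)$ it is the projectivization of $W_\sigma$. Hence it is continuous, and its pull-back to the Fermat surface factors through $\Gamma$. By (H3) it also factors through $\pi_1(U_F)$.

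For the last assertion we may move $z$ slightly, so that $t\in U(\R)$. Complex conjugation at the base point $t$ inverts the simple loops around the two punctures adjacent to $t$. At least one of these loops has image of order greater than $2$. So the image of complex conjugation is not $1$. \qed

\subsection{The place above $\ell$}

In this subsection we are in case II. Let $\mathfrak l$ denote the place above $\ell$, both in $F$ and in $M$. We will detect wild ramification at $\mathfrak l$ by reducing modulo $2$. Congruences of this kind between hypergeometric representations are used in [Da 00].

\begin{lema}\label{lem:mod2}
There are characters $\kappa_1,\kappa_2:G_M\to\mu_\ell$, with $\kappa_1/\kappa_2$ cutting out $M(\delta^{1/\ell})$, such that the $M$-linear trace of every $s\in\pi_1(\cV_M)$ on $V_2(\cA)$ is congruent to $\kappa_1(s)+\kappa_2(s)$ modulo $2$.
\end{lema}

\pf By Chebotarev's theorem for the scheme $\cV_{\Z[\zeta_N,1/S]}$, it suffices to treat the Frobenius element of a closed point with $XYZ\neq0$. Let $\mathbb F$ be its residue field. Let $\psi$ be the $2\ell$-th power residue symbol of $\mathbb F$ (or its inverse, according to the normalization), with $\psi(0)=0$. Put $\phi=\psi^2$, a character of order $\ell$. The trace is
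$$-\sum_{x\in\mathbb F}\psi\bigl(x^\ell(x-1)^{2\ell-4}(Cx-A)^2\bigr)\equiv
\phi(-A)+\sum_{x\neq1}\phi\Bigl(\frac{Cx-A}{(x-1)^2}\Bigr)\pmod 2,$$
since $\psi(x)^\ell=\pm1$ for $x\neq0$.

The substitution $x=1+1/v$ turns the last sum into $\sum_{v\in\mathbb F}\phi(Bv^2+Cv)$. The involution $v\mapsto-C/B-v$ preserves the summand and has exactly one fixed point. So this sum is congruent to $\phi(-C^2/4B)$. As $\phi$ is trivial on $\ell$-th powers, the trace is congruent to $\phi(\alpha)+\phi(\gamma^2/4\beta)$. These two terms are the values of Kummer characters, whose quotient is the one attached to $\delta$. \qed

\begin{lema}\label{lem:local}
Suppose that $\delta$ is not an $\ell$-th power in $\Q_\ell$, and let $q\neq\ell$. For every $z\in\cV(\Z_\ell)$, the group $R_\sigma(\rho_z(G_{F_{\mathfrak l}}))$ is not contained in a torus.
\end{lema}

\pf Suppose that it is. Then $G_{M_{\mathfrak l}}$ acts on $W_\sigma$ as a sum of two characters, so inertia acts through a finite group. It follows that $\cA_z$ has potentially good reduction. Indeed, $\Z[\zeta_N]$ acts on the toric part of the semistable reduction, so a non-zero toric part would make the inertia image infinite on every $W_\sigma$.

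Let $s$ be a commutator in $G_{F_{\mathfrak l}}$. It lies in the inertia subgroup of $G_{M_{\mathfrak l}}$, and it acts on $W_\sigma$ as a scalar. By [S-T 68], $s$ acts on the prime-to-$\ell$ Tate modules through an automorphism of the good reduction, and this automorphism commutes with $\Z[\zeta_N]$. Its $M$-linear characteristic polynomial therefore lies in $M[T]$ and is independent of the coefficient prime. So it equals $(T-\xi)^2$ with $\xi\in\Z[\zeta_N]$, and the trace of $s$ on $V_2(\cA_z)$ is $2\xi$.

Distinct $\ell$-th roots of unity are incongruent modulo $2$, so Lemma \ref{lem:mod2} gives $\kappa_1(s)=\kappa_2(s)$. Hence $M_{\mathfrak l}(\delta^{1/\ell})$ is abelian over $F_{\mathfrak l}$. But $[M_{\mathfrak l}:\Q_\ell]$ is prime to $\ell$, so $\delta$ is not an $\ell$-th power in $M_{\mathfrak l}$. The Galois group in question is then dihedral of order $2\ell$, a contradiction. \qed

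\subsection{The compatible system}

From now on we assume the hypothesis of Theorem \ref{teo:fermat}. Let $\rho:G_F\to\Gamma$ be admissible. Write $\rho_q$ for the resulting $2g$-dimensional $q$-adic representation, and $r_\sigma$ for the representation of $G_M$ on $W_\sigma$.

At each place, these representations come from a single abelian variety $\cA_z$, the same for all $q$ and $\sigma$. Therefore $\rho_q$ is unramified outside $S\cup\{q\}$, and its Frobenius traces are integers independent of $q$. For the same reason, the $r_\sigma^{ss}$ form a weakly compatible system with coefficients in $M$, pure of weight one. By (H1) its Hodge--Tate weights are $\{0,1\}$.

Fix a prime $q>5$, $q\notin S$, in the set given by Theorem \ref{teo:BGGT} for this system. Fix also $\sigma:M\to\Qq$.

\begin{lema}\label{lem:piece}
The representation $r_\sigma^{ss}$ is of abelian origin.
\end{lema}

\pf We distinguish two cases.

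$\bullet$ Reducible case: The two constituents are de Rham, so they come from algebraic Hecke characters of the CM field $M$. They have weight one and Hodge--Tate weights in $\{0,1\}$, so their infinity types are CM types. By the theory of complex multiplication, each of them occurs, over a finite extension of $M$, in the Tate module of an abelian variety of the reflex type. We conclude by Lemma \ref{lem:origin}(a).

$\bullet$ Irreducible case: By Tate's lifting theorem (see [Pat 19]), $R_\sigma\circ\rho$ lifts to a continuous $r:G_F\to\GL_2(\Qq)$. The character $\chi_q^{-1}\det r$ is the product of a character of finite order and a character with pro-$q$ image. The latter has a square root, because $q$ is odd. After a twist we may thus assume that $\chi_q^{-1}\det r$ has finite order.

We have $r|_{G_M}=r_\sigma\otimes\eta$ for some character $\eta$. The character $\chi_q^{-1}\det r_\sigma$ is de Rham with all Hodge--Tate weights zero, so it has finite order. Hence $\eta$ has finite order. It follows that $r$ is finitely ramified and de Rham with weights $\{0,1\}$. It is odd by Lemma \ref{lem:descent}. By the choice of $q$, the restriction of $\bar r$ to $G_{M(\zeta_q)}$ is irreducible, and so is its restriction to $G_{F(\zeta_q)}$.

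In case I, and in case II with $\ell\equiv3\pmod4$, the degree of $F$ is odd. In the remaining case $r|_{G_{F_{\mathfrak l}}}$ is indecomposable by Lemma \ref{lem:local}. So Theorem \ref{teo:Snowden} applies to $r$. Since $r$ and $r_\sigma$ agree on an open subgroup, we conclude again by Lemma \ref{lem:origin}(a). \qed

\subsection{Realization by an abelian variety}

\begin{prop}\label{prop:motivic}
For every admissible $\rho$ there are $m\geq1$ and an abelian variety $D/F$, with good reduction outside $S$, such that $V_2(D)\cong(\rho_2^{ss})^{\oplus m}$.
\end{prop}

\pf By Lemma \ref{lem:piece} and Lemma \ref{lem:origin}(b), $r_{\sigma'}^{ss}$ is of abelian origin for every $\sigma':M\to\Qq$. The sum of these representations is the restriction of $\rho_q^{ss}\otimes\Qq$ to $G_M$. Parts (a) and (c) of Lemma \ref{lem:origin} then give $D$ and $m$ with $V_q(D)\cong(\rho_q^{ss})^{\oplus m}$.

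The Frobenius traces of both sides are independent of the coefficient prime, so the same isomorphism holds $2$-adically. As $\rho_2$ is unramified outside $S$, the variety $D$ has good reduction outside $S$. \qed

\subsection{Conclusion: the algorithm}

We now prove Theorem \ref{teo:fermat}. For $\nu\geq\max S$, let $\cE_\nu$ be the set of homomorphisms $G_F\to\Gamma_\nu$ that are admissible at $\infty$ and at all $p\leq\nu$, and unramified above all primes $p>\nu$. Reduction maps $\cE_{\nu+1}$ to $\cE_\nu$. Every $z\in\cV(\Z)$ gives an element of each $\cE_\nu$.

The set $\cE_\nu$ is finite and computable. Indeed, the $\Gamma_\nu$-cover can be computed from the torsion of the jacobian, and Hermite's theorem lists the homomorphisms with the prescribed ramification. Admissibility at $p$ asks for a point of $\cV(\Z_p)$ whose fibre is a prescribed $\Gamma_\nu$-torsor over $F_w$. This is a first order statement about $\Q_p$ or $\R$, hence decidable ([Co 69]).

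Enumerate the pairs $(D,m)$, where $D$ is an abelian scheme of dimension $mg$ over $\mathcal O_F[1/S]$, given by projective equations. From the equations one computes Frobenius traces and an upper bound for $h_{\rm Fal}(D)$ (for computations of this kind see [A-L 24]). Let $T_m$ be the set given by Theorem \ref{teo:Faltings}(a) for $s=2mg$. Let $j_m$ be the least integer with
$$2^{j_m}>4mg\sqrt{{\rm N}w}\qquad\mbox{for all } w\in T_m.$$
We say that $(D,m)$ {\it matches} an element of $\cE_\nu$ if $2^{j_m}\mid\nu!$ and, for all $w\in T_m$, the Frobenius trace of $D$ at $w$ is congruent modulo $2^{j_m}$ to $m$ times the Frobenius trace of that element on $\cA[2^{j_m}]$. If a pair matches an element, it matches all its preimages at higher levels.

\medskip
\noindent Algorithm: Increase $\nu$ until every element of $\cE_\nu$ is matched by one of the first $\nu$ pairs.

\medskip
Suppose that this never happens. Then the unmatched elements form an inverse system of non-empty finite sets. An element of its limit is a homomorphism $\rho:G_F\to\Gamma$.

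We check that $\rho$ is admissible. Fix $w\mid p$. For large $\nu$, the set of $z\in\cV(\Z_p)$ that give $\rho|_{G_{F_w}}$ at level $\nu$ is non-empty, open and closed, and these sets decrease with $\nu$. They have a common point, by compactness if $p<\infty$, and because $\cV(\R)$ has finitely many components if $p=\infty$. For this point $\rho_z$ and $\rho|_{G_{F_w}}$ are conjugate at every level, hence conjugate in the profinite group $\Gamma$.

By Proposition \ref{prop:motivic}, one fixed pair matches the reductions of $\rho$ at all large levels. This is a contradiction, so the algorithm stops.

Let $\nu$ be the level at which it stops, and let $z\in\cV(\Z)$ with $XYZ\neq0$. One of the first $\nu$ pairs $(D,m)$ matches the element given by $z$. By the Weil bounds, $\cA_z^m$ and $D$ have equal Frobenius traces on $T_m$. By Theorem \ref{teo:Faltings}(a) and Faltings' theorems, they are isogenous over $F$. Theorem \ref{teo:Faltings}(b) now bounds $h_{\rm Fal}(\cA_z)$, and Lemma \ref{lem:height} bounds $h(t)$. \qed

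\section{Squares}

In this section and the next we write $T_i=n+id$ and prove the following statement.

\begin{teo}\label{teo:terms}
Let $\ell$ be a prime, $k=k_0(\ell)$, and $\Sigma$ a finite set of primes. One can compute a bound for $\max(|n|,|d|)$, valid for all coprime $n,d$ such that $T_0,\dots,T_{k-1}$ are non-zero and have valuation divisible by $\ell$ at every prime outside $\Sigma$.
\end{teo}

We may assume that $d\neq0$ and that $\Sigma$ contains all primes up to $k$. A prime outside $\Sigma$ then divides at most one of $d,T_0,\dots,T_{k-1}$.

Let $\ell=2$, so that $k=5$. We have the identity
\begin{equation}\label{eq:five}
T_0T_4\,(2T_2^2+d^2)^2+27\,T_2^2\,d^4=4\,(T_1T_3)^3. \tag{4.1}
\end{equation}
It is the homogeneous form of $(v-4)(2v+1)^2+27v=4(v-1)^3$, with $v=T_2^2/d^2$.

The three terms of \eqref{eq:five} are non-zero. Outside $\Sigma$ they are coprime, and their valuations are divisible by $2$, $4$ and $6$ respectively. Dividing by their greatest common divisor, we obtain a primitive solution of
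$$\alpha X^2+\beta Y^4=\gamma Z^6,$$
where $\alpha,\beta,\gamma$ divide $\prod_{p\in\Sigma}p^5$. We apply Theorem \ref{teo:fermat} to each of these finitely many equations. This bounds the height of
$$t=\frac{(v-4)(2v+1)^2}{4(v-1)^3}.$$
Since $t$ is a non-constant rational function of $n/d$, the height of $n/d$ is bounded as well. This proves Theorem \ref{teo:terms} for $\ell=2$.

\medskip
\noindent Remark: Five terms are necessary, because $n(n+d)(n+2d)(n+3d)=6y^2$ has infinitely many coprime solutions (see [Pr 26]).

\section{Odd exponents and examples}

\subsection{Harmonic quadruples}

Let $\ell$ be odd. Write $L:\Q_\ell^*\to\Q_\ell^*/\Q_\ell^{*\ell}$ for the quotient map, with the target written additively. Note that $L(-1)=0$. Let $\mathcal H$ be the set of $\mu\in\Q\smallsetminus\{0,\pm1\}$ such that $\mu$, $\mu-1$ and $\mu+1$ have valuation divisible by $\ell$ at every prime outside $\Sigma$. We call $\mu\in\mathcal H$ {\it exceptional} if $\ell\equiv1\pmod4$ and
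$$L(2)=L(\mu)=L(\mu-1)=L(\mu+1)=0.$$

\begin{prop}\label{prop:harmonic}
One can compute a bound for the heights of the non-exceptional elements of $\mathcal H$.
\end{prop}

\pf Write $\mu=P/Q$ in lowest terms. The identity $P^2+(Q^2-P^2)=Q^2$ gives a primitive solution of
$$\alpha X^{2\ell}+\beta Y^\ell=\gamma Z^{2\ell},$$
where $\alpha,\beta,\gamma$ divide $\prod_{p\in\Sigma}p^{2\ell-1}$. Here $t=\mu^2$, and $L(\delta)$ is equal to
$$\lambda(\mu):=L\bigl(4\mu^2(1-\mu^2)\bigr).$$
So Theorem \ref{teo:fermat} bounds $h(\mu)$ if $\ell\equiv3\pmod4$ or $\lambda(\mu)\neq0$.

Now let $\ell\equiv1\pmod4$, and put $\mu'=(\mu-1)/(\mu+1)$. Since $2\in\Sigma$, the numbers $\mu^{\pm1}$ and $\mu'^{\pm1}$ all lie in $\mathcal H$. A bound for the height of any one of them bounds $h(\mu)$. It remains to show that $\mu$ is exceptional if $\lambda$ vanishes at all four.

We have $\lambda(\mu)-\lambda(\mu^{-1})=6L(\mu)$. As $\ell\geq5$, this gives $L(\mu)=0$. In the same way $L(\mu')=0$, so $L(\mu-1)$ and $L(\mu+1)$ have a common value $c$. Using $1-\mu'^2=4\mu/(\mu+1)^2$, we obtain
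$$0=\lambda(\mu)=2L(2)+2c,\qquad 0=\lambda(\mu')=4L(2)-2c.$$
Hence $L(2)=c=0$, and $\mu$ is exceptional. \qed

\subsection{Choice of a quadruple in the progression}

For all integers $j$ and $r\geq1$ we have
\begin{equation}\label{eq:harm}
\begin{aligned}
(r+1)T_{j+r}-T_{j-r(r+1)}&=r\,T_{j+2r+2},\\
(r+1)T_{j+r}+T_{j-r(r+1)}&=(r+2)\,T_j.
\end{aligned}\tag{5.1}
\end{equation}
So whenever the four indices lie between $0$ and $k-1$, the number
$$\mu_{j,r}=(r+1)\,T_{j+r}/T_{j-r(r+1)}$$
belongs to $\mathcal H$. Reading the progression backwards with $r=1$, we see that the same is true of $\mu^*=2T_3/T_6$, for which $\mu^*-1=T_0/T_6$ and $\mu^*+1=3T_4/T_6$.

Each of these numbers is a M\"obius transform of $n/d$. By Proposition \ref{prop:harmonic}, it suffices to show that one of them is not exceptional. Suppose that they all are.

Since $k\geq7$, the number $\mu_{2,1}$ is available. Thus $\ell\equiv1\pmod4$ and $L(2)=0$. In particular $u\geq3$, and so $k\geq8$.

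Put $\tau_i=L(T_i)$. From $\mu_{j,1}$ and \eqref{eq:harm} we obtain
\begin{equation}\label{eq:tau}
\tau_{j-2}=\tau_{j+1}=\tau_{j+4}=\tau_j+L(3)\qquad(2\leq j\leq k-5). \tag{5.2}
\end{equation}
For $j=3$ this gives $\tau_4=\tau_3+L(3)$, whereas $\mu^*$ gives $\tau_3=\tau_4+L(3)$. Hence $L(3)=0$. Therefore $u\geq5$ and $k=u^2-u+1$.

Now \eqref{eq:tau} shows that all the $\tau_i$ are equal. Take $r=u-2$ and $j=r(r+1)$. The indices in \eqref{eq:harm} lie between $0$ and $u(u-1)=k-1$, and
$$\mu_{j,r}+1=u\,T_j/T_0.$$
Thus $L(u)=0$, contrary to the definition of $u$. This completes the proof of Theorem \ref{teo:terms}. \qed

\noindent Proof of Theorem \ref{teo:main}: Let $\Sigma$ consist of the primes dividing $b\cdot k!$. Any other prime divides at most one factor on the left of \eqref{eq:main}, and so divides it to a power that is a multiple of $\ell$. Theorem \ref{teo:terms}, applied to the first $k_0(\ell)$ terms, bounds $n$ and $d$. A finite search gives the solutions. \qed

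\noindent Proof of Theorem \ref{teo:curves}: Let $k=k_0(\ell)$. After an affine change of variable we have $f(x)=x(x+1)\cdots(x+k-1)f_1(x)$, with $f_1(-i)\neq0$ for $0\leq i<k$. Let $\Sigma$ contain the primes up to $k$, the primes in the denominators of the coefficients of $f_1$, and those at which some $f_1(-i)$ is not a unit.

Take an affine rational point with $y\neq0$, and write $x=n/d$ in lowest terms. If $p\notin\Sigma$ divides $T_i$, then $p\nmid d$ and $x\equiv-i\pmod p$. Hence $v_p(T_i)=v_p(f(x))$, which is divisible by $\ell$. Theorem \ref{teo:terms} now bounds the height of $x$. \qed

\subsection{Examples}

For $\ell=2$, Theorem \ref{teo:curves} applies to all the genus $2$ curves
$$b\,y^2=x(x+1)(x+2)(x+3)(x+4)(x-a),$$
with $b\in\Q^*$ and $a\in\Q\smallsetminus\{0,-1,-2,-3,-4\}$.

For odd $\ell$, seven terms suffice unless $\ell$ is a Wieferich prime congruent to $1$ modulo $4$. The only Wieferich primes below $6.7\cdot10^{15}$ are $1093$ and $3511$ ([D-K 11]), and $3511\equiv3\pmod4$. From $3^7=1+2\cdot1093$ we get
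$$3^{1092}\equiv1+312\cdot1093\pmod{1093^2}.$$
So $u(1093)=3$ and $k_0(1093)=8$.

In general $u(\ell)<4(\log\ell)^2$ by [Len 79]. Hence $k_0(\ell)\leq16(\log\ell)^4$ for every odd prime $\ell$.

\section{Bibliography}

\begin{description}
\item[{\rm[A-L 24]}] Alp\"oge, L., Lawrence, B., {\it Conditional algorithmic Mordell}, arXiv:2408.11653

\item[{\rm[A-S 83]}] Aoki, N., Shioda, T., {\it Generators of the N\'eron--Severi group of a Fermat surface}, in ``Arithmetic and Geometry I'', Progr. Math. {\bf 35} (1983) 1-12

\item[{\rm[Al 21]}] Alp\"oge, L., {\it Modularity and effective Mordell I}, arXiv:2109.07917

\item[{\rm[B-H 89]}] Beukers, F., Heckman, G., {\it Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. {\bf 95} (1989) 325-354

\item[{\rm[B-S 20]}] Bennett, M., Siksek, S., {\it A conjecture of Erd\H{o}s, supersingular primes and short character sums}, Ann. of Math. {\bf 191} (2020) 355-392

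\item[{\rm[BBGH 06]}] Bennett, M., Bruin, N., Gy\H{o}ry, K., Hajdu, L., {\it Powers from products of consecutive terms in arithmetic progression}, Proc. London Math. Soc. {\bf 92} (2006) 273-306

\item[{\rm[BGGT 14]}] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. {\bf 179} (2014) 501-609

\item[{\rm[Co 69]}] Cohen, P., {\it Decision procedures for real and $p$-adic fields}, Comm. Pure Appl. Math. {\bf 22} (1969) 131-151

\item[{\rm[D-G 95]}] Darmon, H., Granville, A., {\it On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. {\bf 27} (1995) 513-543

\item[{\rm[D-K 11]}] Dorais, F., Klyve, D., {\it A Wieferich prime search up to $6.7\times10^{15}$}, J. Integer Seq. {\bf 14} (2011)

\item[{\rm[D-M 86]}] Deligne, P., Mostow, G., {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf 63} (1986) 5-89

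\item[{\rm[Da 00]}] Darmon, H., {\it Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. {\bf 102} (2000) 413-449

\item[{\rm[F-K 25]}] Fan, S., von K\"anel, R., {\it Rational points and rational moduli spaces}, arXiv:2501.17155

\item[{\rm[Fa 83]}] Faltings, G., {\it Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983) 349-366

\item[{\rm[G-R 14]}] Gaudron, \'E., R\'emond, G., {\it Polarisations et isog\'enies}, Duke Math. J. {\bf 163} (2014) 2057-2108

\item[{\rm[Gr 66]}] Grothendieck, A., {\it Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. {\bf 2} (1966) 59-78

\item[{\rm[K-K 23]}] von K\"anel, R., Kret, A., {\it Integral points on coarse Hilbert moduli schemes}, arXiv:2307.06944

\item[{\rm[Len 79]}] Lenstra, H.W., {\it Miller's primality test}, Inform. Process. Lett. {\bf 8} (1979) 86-88

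\item[{\rm[Lev 08]}] Levin, A., {\it Variations on a theme of Runge: effective determination of integral points on certain varieties}, J. Th\'eor. Nombres Bordeaux {\bf 20} (2008) 385-417

\item[{\rm[Pat 19]}] Patrikis, S., {\it Variations on a theorem of Tate}, Mem. Amer. Math. Soc. {\bf 258} (2019)

\item[{\rm[Paz 12]}] Pazuki, F., {\it Theta height and Faltings height}, Bull. Soc. Math. France {\bf 140} (2012) 19-49

\item[{\rm[Pr 26]}] Pratt, K., {\it Perfect powers with small exponents from products of terms in progression}, arXiv:2611.33008

\item[{\rm[PVZ 16]}] Patrikis, S., Voloch, J.F., Zarhin, Y., {\it Anabelian geometry and descent obstructions on moduli spaces}, Algebra Number Theory {\bf 10} (2016) 1191-1219

\item[{\rm[Ri 76]}] Ribet, K.A., {\it Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. {\bf 98} (1976) 751-804

\item[{\rm[S-T 68]}] Serre, J-P., Tate, J., {\it Good reduction of abelian varieties}, Ann. of Math. {\bf 88} (1968) 492-517

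\item[{\rm[Sn 09]}] Snowden, A., {\it On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266

\item[{\rm[vK 21]}] von K\"anel, R., {\it The effective Shafarevich conjecture for abelian varieties of $\GL_2$-type}, Forum Math. Sigma {\bf 9} (2021)
\end{description}

\end{document}
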